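\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem*{FJThm}{Theorem (Favre--Jonsson)}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}

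\title[Degree growth]{The exact order of degree growth of polynomial maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of growth of the degrees of the iterates of a dominant polynomial self-map $f$ of affine $d$-space, over any field. Namely, $\deg f^n$ is comparable to $n^\ell\lambda^n$, where $\lambda$ is the dynamical degree and $\ell$ is an integer between $0$ and $d-1$. This proves a conjecture of Silverman for all polynomial maps. Over $\overline\Q$ and for $\lambda>1$, we deduce that his canonical height is finite everywhere and positive on a Zariski dense set. The proof combines the Lipschitz estimate of Boucksom, Favre and Jonsson on dual complexes with a Perron--Frobenius theorem for piecewise linear maps.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Let $f=(f_1,\dots,f_d):\A^d\to\A^d$ be a dominant polynomial map over a field $k$, and set $\deg f:=\max_i\deg f_i$. The degrees of the iterates form a submultiplicative sequence. Hence the \emph{dynamical degree}
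\begin{equation*}
  \lambda:=\lim_{n\to\infty}(\deg f^n)^{1/n}
\end{equation*}
exists, and $\deg f^n\ge\lambda^n$ for all $n$. This number says nothing more about the factor $\lambda^{-n}\deg f^n$, which accounts for all of the growth when $\lambda=1$.

In the plane this factor is understood~\cite{FJ07,FJ11}. Write $a_n\asymp b_n$ if $a_n/b_n$ stays between two positive constants for $n\ge1$.
\begin{FJThm}
  For a dominant polynomial self-map of $\C^2$, either $\deg f^n\asymp\lambda^n$, or $\lambda$ is an integer and $\deg f^n\asymp n\lambda^n$.
\end{FJThm}
Silverman~\cite[Conjecture~2]{Sil14} conjectured that for any dominant rational self-map of $\P^d$, the number
\begin{equation*}
  \ell_f:=\inf\Big\{\ell\ge0\ \Big|\ \sup_{n\ge1}\frac{\deg f^n}{n^\ell\lambda^n}<\infty\Big\}\tag{*}
\end{equation*}
is an integer between $0$ and $d$.

Growth of the form $n^\ell\lambda^n$ has been established in several situations. For endomorphisms of projective varieties it comes from the Jordan form of the action on the N\'eron--Severi space (see~\cite{HJ26}), and for monomial maps from that of the exponent matrix~\cite{Lin12}. Plane automorphisms were treated by Friedland and Milnor~\cite{FM89}, and birational surface maps by Diller and Favre~\cite{DiF01}. If $\lambda^2$ exceeds the second dynamical degree and $k$ has characteristic zero, then $\deg f^n\asymp\lambda^n$, by~\cite{BFJ08} for surfaces and by Dang and Favre~\cite{DF21} in general. This hypothesis thus excludes every map with $\ell_f>0$. When $\lambda=1$, lower bounds and examples were given in~\cite{Ure18,Des18,CX20,LU21}. The sequence $\lambda^{-n}\deg f^n$ of a general rational map, and the possibility of intermediate growth, are studied by Hodge-theoretic methods in a recent preprint of Hu~\cite{Hu26}. We know of no earlier result that rules out growth like $n^{3/2}$, $n\log n$ or $2^n\sqrt n$ for polynomial maps in arbitrary dimension.

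\bigskip
We prove the conjecture for polynomial maps, with matching upper and lower bounds.
\begin{thmA}
  Let $f:\A^d\to\A^d$ be a dominant polynomial map over any field. Then there is an integer $\ell\ge0$ such that
  \begin{equation*}
    \deg f^n\asymp n^\ell\lambda^n.
  \end{equation*}
  It satisfies $(\ell+1)\,[\Q(\lambda):\Q]\le d$.
\end{thmA}
In particular, a polynomial map or automorphism whose degrees grow subexponentially has growth $1,n,\dots,n^{d-2}$ or $n^{d-1}$. The bound on $\ell$ forces $\lambda$ to be algebraic; for maps with the spectral gap above, compare~\cite{DF21,AX26}.

The bound is sharp. Take a primitive nonnegative integer matrix $M$ of size $s$ with irreducible characteristic polynomial. Form a block matrix with $\ell+1$ copies of $M$ on the diagonal and identity blocks just above it. The associated monomial self-map of $\A^{(\ell+1)s}$ has growth $n^\ell\lambda^n$, where $\lambda$ is the spectral radius of $M$.

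\medskip
We obtain Theorem~A from a statement that exhibits the Jordan block responsible for $n^\ell$. For a real valuation $v$ of $k(x_1,\dots,x_d)$ that is trivial on $k$, put
\begin{equation*}
  h(v):=\max\{0,-v(x_1),\dots,-v(x_d)\}
  \quad\text{and}\quad
  (f_*v)(P):=v(P\circ f).
\end{equation*}
Suppose for the moment that $k$ is algebraically closed of characteristic zero. Choose a simple normal crossing compactification of $\A^d$ on which $\id,f,\dots,f^{d-1}$ extend to morphisms to $\P^d$. The cone $\Sigma$ over the dual complex of its boundary consists of quasimonomial valuations, and there is a natural retraction $r$ of the space of all valuations onto $\Sigma$. A substitute for $\Sigma$ in positive characteristic is built in~\S\ref{S13}.

The map $T:=r\circ f_*:\Sigma\to\Sigma$ is linear on each of finitely many rational polyhedral cones, called \emph{cells}. A \emph{Jordan chain} with eigenvalue $\rho>0$ is a sequence $w_0,\dots,w_q$ of nonzero points of one cell such that $Tw_j=\rho(w_j+w_{j+1})$, where $w_{q+1}:=0$.
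\begin{thmB}
  The map $T$ has the following properties.
  \begin{itemize}
  \item[(i)]
    Every Jordan chain $w_0,\dots,w_q$ with eigenvalue $\rho$ satisfies
    \begin{equation*}
      h(f^n_*w_0)=\rho^n\sum_{j=0}^q\binom nj h(w_j)\quad\text{for all $n\ge0$}.
    \end{equation*}
  \item[(ii)]
    Some Jordan chain with eigenvalue $\lambda$ satisfies $h(f^n_*w_0)\asymp\deg f^n$.
  \end{itemize}
\end{thmB}
Thus $(\lambda,\ell)$ is the lexicographically largest pair $(\rho,q)$ that comes from a Jordan chain. It can be read off from the finite combinatorial object $(\Sigma,T)$.

Bellon and Viallet~\cite{BV99} predicted that degree sequences satisfy linear recurrences. This is true for polynomial maps of the plane~\cite{FJ11} but false for rational maps~\cite{HP07,BDJ20}. For polynomial maps it always holds up to a bounded factor.
\begin{corC}
  There is a divisorial valuation $v$ such that the sequence $h(f^n_*v)$ satisfies a linear recurrence over $\Q$ of order at most $d$, and $h(f^n_*v)\asymp\deg f^n$.
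\end{corC}

Silverman introduced~(*) in order to define a canonical height
\begin{equation*}
  \widehat{\hgt}_f(y):=\limsup_{n\to\infty}\frac{\hgt(f^n(y))}{n^{\ell_f}\lambda^n},
\end{equation*}
where $\hgt$ is the logarithmic Weil height, and he asked whether it is finite when $\lambda>1$. We show that his normalization is the right one.
\begin{corD}
  Assume $k=\overline\Q$ and $\lambda>1$. Then $\widehat{\hgt}_f\le C(1+\hgt)$ on $\A^d(\overline\Q)$ for some constant $C$. Moreover, the points $y\in\A^d(\overline\Q)$ with
  $\liminf_n\hgt(f^n(y))/(n^\ell\lambda^n)>0$ are Zariski dense.
\end{corD}
Such points have arithmetic degree exactly $\lambda$. Points of maximal arithmetic degree were found for certain plane maps in~\cite{JW12,KS14}, and Matsuzawa and Xie~\cite{MX24} found points of arithmetic degree arbitrarily close to $\lambda$ for any rational map. See also~\cite{HS26} for recent work on height growth.

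\bigskip
Our starting point is the refinement of Izumi's theorem due to Boucksom, Favre and Jonsson~\cite{BFJ14}. On a fixed dual complex, all the functions $v\mapsto-v(P)/\deg P$ are convex on faces and share one Lipschitz constant. The functions $h\circ f^n_*$ can therefore be rescaled, at whatever rate they happen to grow, so as to subconverge to a nonzero continuous function $\theta$. This limit is convex on each cone and satisfies $\theta\circ T\ge\lambda\theta$. It plays the role of the nef eigenclasses of~\cite{BFJ08,DF21}.

The main step is to find a Jordan chain that starts where $\theta>0$. An eigenvector need not exist there. We use the convexity of $\theta$ to push points away from its zero set, and obtain an approximate eigenvector whose error is nonnegative and small in each barycentric coordinate. For a suitable triangulation, such a point generates an exact Jordan chain.

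It remains to pass from $T$ back to $f$, which is part~(i) of Theorem~B. For this we study the endomorphism induced by $f$ on the graded ring of a valuation of higher rank. For monomial eigenvectors, leading parts were used in this way by Blanc and van Santen~\cite{BvS22}. Our argument relies on $f$ being polynomial, and it leaves Silverman's conjecture open for general rational maps.

\medskip
The complex $\Sigma$ is constructed in~\S\ref{S1}. The existence of Jordan chains, which involves no algebraic geometry, is the subject of~\S\ref{S2}. We prove Theorem~B in~\S\ref{S3} and derive the other results in~\S\ref{S4}.

\section{Background}\label{S1}
Degrees are insensitive to field extensions, so we take $k$ algebraically closed. We also assume $d\ge2$, the case $d=1$ being elementary. Put $R:=k[x_1,\dots,x_d]$ and let $K$ be its fraction field. A map is \emph{homogeneous} if it commutes with multiplication by nonnegative scalars.

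\subsection{Valuations}\label{S11}
Let $\Val$ be the set of valuations $v:K^*\to\R$ that are trivial on $k$, with the topology of pointwise convergence. We write $\deg_v:=-v$, and denote by $v_\infty$ the valuation with $\deg_{v_\infty}=\deg$. We write $v\preceq w$ if $\deg_v\le\deg_w$ on $R$.

The map $f_*:\Val\to\Val$ is continuous and homogeneous. It preserves $\preceq$, because $f^*R\subset R$. The functions
\begin{equation*}
  h_n(v):=h(f^n_*v)=\max\{0,\deg_v(x_1\circ f^n),\dots,\deg_v(x_d\circ f^n)\}
\end{equation*}
are therefore nondecreasing for $\preceq$. Since $\deg_vP\le h(v)\deg P$ for nonzero $P\in R$, we have
\begin{equation}\label{e11}
  0\le h_n(v)\le h(v)\deg f^n
  \quad\text{and}\quad
  h_n(v_\infty)=\deg f^n.
\end{equation}
The next lemma is Berkovich's contraction of a polydisc~\cite[\S6.1]{Ber90}.
\begin{lem}\label{L11}
  Let $\Val_1:=\{h=1\}\subset\Val$. There is a homotopy $\gamma_s:\Val_1\to\Val_1$, $0\le s\le1$, from the identity to the constant map $v_\infty$, such that $v\preceq\gamma_s(v)$ for all $s$ and $v$.
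\end{lem}
\begin{proof}
  Expand $P(x+y)=\sum_\alpha P_\alpha(x)y^\alpha$ and set
  \begin{equation*}
    \exp(\deg_{\gamma_s(v)}P):=\max_\alpha\,\exp(\deg_vP_\alpha)\,(es)^{|\alpha|},
  \end{equation*}
  with $0^0=1$. By Gauss's lemma this defines a valuation. It depends continuously on $(s,v)$ and satisfies $h=1$. The term $\alpha=0$ shows that $v\preceq\gamma_s(v)$ and that $\gamma_0=\id$. For $s=1$, every term is at most $e^{\deg P}$, with equality when $x^\alpha$ is a monomial of top degree in $P$. Hence $\gamma_1(v)=v_\infty$.
\end{proof}

\subsection{Dual complexes}\label{S12}
We use the setting of~\cite[\S1]{BFJ14}; see also~\cite[\S\S3--4]{JM12}. Let $X$ be a smooth projective variety of dimension $d$. Let $Z=\sum_ib_iE_i$ be an effective divisor with connected simple normal crossing support, such that each $E_J:=\bigcap_{j\in J}E_j$ is empty or irreducible.

Suppose $E_J\ne\emptyset$. Let $\kappa_J$ be its function field, and let $z_j$, $j\in J$, be local equations of the $E_j$ at its generic point. A rational function $a\ne0$ with poles only along $Z$ has a formal expansion $a=\sum c_\alpha z^\alpha$, where $c_\alpha\in\kappa_J$ and the exponents $\alpha\in\Z^J$ are bounded below. Each $t\in\R_{\ge0}^J$ defines a \emph{quasimonomial} valuation $v$ by
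\begin{equation}\label{e12}
  v(z_j)=t_j/b_j,\qquad v(a)=\min\{v(z^\alpha)\mid c_\alpha\ne0\}.
\end{equation}
Only the finitely many minimal exponents matter in this minimum. The valuation is divisorial when $t$ is rational and nonzero. The orthants $\R^J_{\ge0}$ form a cone complex $\Sigma(X,Z)$. Its slice $\{v(Z)=\sum t_j=1\}$ is the \emph{dual complex} $\Delta(X,Z)$.

For a real valuation $u$ of $k(X)$ that is trivial on $k$, let $r_X(u)\in\Sigma(X,Z)$ be the point with coordinates $b_iu(E_i)$. We need two properties of this retraction.

First, $r_X(u)\le u$ on the local ring of $X$ at the center of $u$. Indeed, the valuation ideals of $r_X(u)$ in this ring are generated by monomials in the $z_j$, on which the two valuations agree.

Second, writing $E_i$ as a difference of globally generated divisors gives
\begin{equation}\label{e13}
  u(E_i)=\min_ju(a_j)-\min_ju(a'_j)
\end{equation}
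for finitely many $a_j,a'_j\in k(X)^*$ that do not depend on $u$. In particular, $r_X$ is continuous.

\begin{thm}[{\cite[Theorem~B]{BFJ14}}]\label{TBFJ}
  Fix an ample line bundle $M$ on $X$. There is a constant $A$ such that, for every effective divisor $D$ on $X$, the function $v\mapsto v(D)$ on $\Delta(X,Z)$ has Lipschitz constant at most
  \begin{equation*}
    A\min_{v\in\Delta(X,Z)}v(D)+A\max_J|(D\cdot M^{d-|J|-1}\cdot E_J)|.
  \end{equation*}
\end{thm}

\subsection{A complex adapted to the map}\label{S13}
Given a finite simplicial complex $\Delta$ with vertex set $I$, we realize it in the standard simplex of $\R^I$ and write $\Sigma\subset\R^I$ for the cone over it.
\begin{prop}\label{P13}
  There exist a finite simplicial complex $\Delta$ of dimension less than $d$, a continuous homogeneous inclusion $\Sigma\subset\Val$, and a continuous homogeneous retraction $r:\Val\to\Sigma$ such that:
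  \begin{itemize}
  \item[(i)]
    on $\Sigma$, the function $h$ is the sum of the coordinates;
  \item[(ii)]
    $v\preceq r(v)$ and $h_j(r(v))=h_j(v)$ for all $v\in\Val$ and $0\le j<d$;
  \item[(iii)]
    for nonzero $P\in R$, the function $v\mapsto\deg_vP$ is a maximum of finitely many rational linear forms on each cone of $\Sigma$, and its Lipschitz constant on each simplex of $\Delta$ is at most $A\deg P$, with $A$ independent of $P$;
  \item[(iv)]
    there is a finite set $\cB$ of rational linear endomorphisms of $\R^I$ such that $T:=r\circ f_*$ satisfies $Tv\in\{Bv\mid B\in\cB\}$ for all $v\in\Sigma$.
  \end{itemize}
\end{prop}
\begin{proof}
  Let $X_0$ be the closure of the image of $(\id,f,\dots,f^{d-1}):\A^d\to(\P^d)^d$. By~\cite[Theorem~7.3]{dJ96} there are an alteration $X\to X_0$ with $X$ smooth and projective, and a finite group $G$ acting on $X$ over $X_0$, with two properties: $k(X)^G/K$ is purely inseparable, and the preimage of $X_0\setminus\A^d$ is a simple normal crossing divisor. After blowing up the strata in order of increasing dimension, all nonempty intersections of its components are irreducible. In characteristic zero we use Hironaka's theorem instead, so that $G$ is trivial and $\A^d\subset X$.

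  For $0\le j<d$, let $Z_j$ be the pullback of the hyperplane at infinity under the morphism $X\to\P^d$ induced by $f^j$. The divisor $Z:=Z_0$ is the pullback of an ample divisor under a generically finite map, so it is connected. Its support contains that of each $Z_j$.

  Let $\Delta:=\Delta(X,Z)/G$. If $G$ is nontrivial, we first take the second barycentric subdivision. The quotient is then a simplicial complex, and each simplex upstairs maps isomorphically onto a simplex of $\Delta$~\cite[\S III.1]{Bre72}. The extensions to $k(X)$ of any $v\in\Val$ form one $G$-orbit. Hence restriction to $K$ embeds $\Sigma$ in $\Val$, and $r_X$ descends to a retraction $r$.

  Let $a\in k(X)^*$ have minimal polynomial $\sum c_iY^i$ over $K$. If $u$ extends $v$, then
  \begin{equation}\label{e14}
    u(a)=\frac{v(c_i)-v(c_j)}{j-i}\quad\text{for some $i\ne j$ with $c_ic_j\ne0$}.
  \end{equation}
  So if a net converges to $v$ in $\Val$, any choice of extensions is eventually bounded at each $a$, and has a subnet that converges to an extension of $v$. Thus $r$ is continuous.

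  We have $h_j(v)=u(Z_j)$ for $j<d$. This gives~(i) and the equalities in~(ii). Near the center of $u$, a polynomial is a regular function divided by a monomial in the $z_j$, and therefore $v\preceq r(v)$.

  The first assertion of~(iii) follows from~\eqref{e12}. For the second, apply Theorem~\ref{TBFJ} to the effective divisor $D=\operatorname{div}(P)+(\deg P)Z$, as in~\cite[Corollary~C]{BFJ14}. The function $v(D)=\deg P-\deg_vP$ vanishes at any vertex lying over $v_\infty$. The intersection numbers are proportional to $\deg P$, since $D\sim(\deg P)Z$.

  Finally, fix $c\in K^*$. By~(iii), the value $(f_*v)(c)$ is given at each $v\in\Sigma$ by one of finitely many rational linear forms. By~\eqref{e13} and~\eqref{e14}, the same holds for $u(E_i)$, where $u$ is any extension of $f_*v$. The quotient map $\Sigma(X,Z)\to\Sigma$ is rational and linear on each of finitely many cones, and~(iv) follows.
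\end{proof}
Property~(ii) implies that $r(v_\infty)=v_\infty$, so $v_\infty\in\Delta$. It also gives $f_*v\preceq Tv$ and $h_{j+1}(v)=h_j(Tv)$ for $j<d$. By induction,
\begin{equation}\label{e15}
  h_n(v)\le h(T^nv)\ \text{ for all $v\in\Sigma$ and $n\ge0$, with equality if $n\le d$}.
\end{equation}

\section{Some piecewise linear analysis}\label{S2}
In this section $\Delta$ is any finite simplicial complex, $\Sigma\subset\R^I$ is the cone over it, and $h$ is the sum of the coordinates $t_i$. We fix a continuous homogeneous map $T:\Sigma\to\Sigma$, and a finite set $\cB$ of linear endomorphisms of $\R^I$ such that $Tv\in\{Bv\mid B\in\cB\}$ for all $v$.

\subsection{Cells and Jordan chains}
Let $\cL$ consist of the linear forms $t_i$ and $t_i\circ(B-B')$, for $i\in I$ and $B,B'\in\cB$. The \emph{cell} of $v\in\Sigma$ is the polyhedral cone
\begin{equation*}
  C_v:=\{w\in\R^I\mid L(w)\in\R_{\ge0}\,L(v)\text{ for all }L\in\cL\}.
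\end{equation*}
It lies in the smallest cone of $\Sigma$ that contains $v$. There are finitely many cells.
\begin{lem}\label{L21}
  If $B\in\cB$ and $Tv=Bv$, then $T=B$ on $C_v$.
\end{lem}
\begin{proof}
  The points at which every $L\in\cL$ has the same sign as at $v$ form a dense convex subset $C^\circ\subset C_v$. Two elements of $\cB$ agree either everywhere or nowhere on $C^\circ$. Hence $\{T=B\}$ is both closed and open in $C^\circ$, and we conclude by connectedness and continuity.
\end{proof}
\begin{defi}
  A \emph{Jordan chain} of length $q$ with eigenvalue $\rho>0$ is a sequence $w_0,\dots,w_q$ of nonzero points of one cell such that $Tw_j=\rho(w_j+w_{j+1})$, where $w_j:=0$ for $j>q$.
\end{defi}
A chain of length $0$ is an eigenvector. Since $T$ is linear on the cell, the $w_j$ are linearly independent, and
\begin{equation}\label{e21}
  T^nw_0=\rho^n\sum_{j=0}^q\binom njw_j\quad\text{for all $n\ge0$}.
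\end{equation}
The following result is a nonlinear relative of Rothblum's theorem on nonnegative Jordan chains of nonnegative matrices~\cite{Rot75}. Compare also Kohlberg's invariant half-lines~\cite{Koh80}.
\begin{thm}\label{T23}
  Let $\lambda>0$. Let $\theta:\Sigma\to\R_{\ge0}$ be continuous, homogeneous, and convex on each cone. Assume that:
  \begin{itemize}
  \item[(a)] $\theta\circ T\ge\lambda\theta$;
  \item[(b)] $\Delta\cap\{\theta\ge\delta\}$ is nonempty and contractible for all small $\delta>0$;
  \item[(c)] $T$ has no eigenvector with eigenvalue greater than $\lambda$.
  \end{itemize}
  Then $T$ has a Jordan chain with eigenvalue $\lambda$ such that $\theta(w_0)>0$.
\end{thm}
The topological input is the next lemma, whose proof is postponed to~\S\ref{S23}.
\begin{lem}\label{L24}
  Assume \textup{(a)} and \textup{(b)}, and fix a simplicial subdivision of $\Delta$. Then one of its simplices, with vertices $e_i$, contains a point $v=\sum s_ie_i$ such that $\theta(v)>0$, $\rho:=h(Tv)\ge\lambda$, and
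  \begin{equation*}
    Tv-\lambda v=\sum\e_is_ie_i\quad\text{with}\quad0\le\e_i\le3(\rho-\lambda).
  \end{equation*}
\end{lem}

\subsection{Proof of Theorem~\ref{T23}}
Consider the finitely many endomorphisms $N=\lambda^{-1}B-\id$ with $B\in\cB$. Write the characteristic polynomial of $N$ as $\sum_{j=m}^{|I|}c_jz^j$ with $c_m\ne0$. Choose $\e>0$ so small that, for each $N$,
\begin{equation}\label{e22}
  \sum_{j>m}|c_j|\,\e^{j-m}<|c_m|.
\end{equation}
On the compact set $\{v\in\Delta\mid h(Tv)\ge\lambda(1+\e/3)\}$, the distance from $v$ to $Tv/h(Tv)$ is continuous, and by~(c) it never vanishes. Let $\e'>0$ be a lower bound for it.

Choose a simplicial subdivision of $\Delta$ with two properties. Its simplices have diameter less than $\e'$, and each of the finitely many forms
\begin{equation*}
  L\circ N^j,\qquad L\in\cL,\quad0\le j<|I|,\quad N\text{ as above},
\end{equation*}
is either nonnegative or nonpositive on each simplex. Such a subdivision is obtained by cutting $\Delta$ along the kernels of these forms and then triangulating finely.

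Let $v$ be given by Lemma~\ref{L24}. The points $v$ and $Tv/\rho$ lie in a common simplex, so $3(\rho-\lambda)<\lambda\e$. Pick $B\in\cB$ with $Bv=Tv$, and let $N=\lambda^{-1}B-\id$. Then $Nv=\sum(\e_i/\lambda)s_ie_i$, with $0\le\e_i/\lambda\le\e$. No form $L\circ N^j$ takes values of opposite signs at the $e_i$, and therefore
\begin{equation}\label{e23}
  L(N^{j+1}v)\in[0,\e]\cdot L(N^jv)\quad\text{for $L\in\cL$ and $0\le j<|I|$}.
\end{equation}
It follows at once that $N^jv\in C_v$ for $j\le|I|$. Moreover, the Cayley--Hamilton theorem and~\eqref{e23} give
\begin{equation*}
  |c_m|\,|L(N^mv)|\le\sum_{j>m}|c_j|\,|L(N^jv)|\le\sum_{j>m}|c_j|\,\e^{j-m}\,|L(N^mv)|.
\end{equation*}
By~\eqref{e22} we get $L(N^mv)=0$. As $\cL$ contains the coordinates, $N^mv=0$.

The nonzero vectors among the $w_j:=N^jv$ thus lie in $C_v$, where $T=\lambda(\id+N)$ by Lemma~\ref{L21}. They form the desired chain.\qed

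\subsection{Proof of Lemma~\ref{L24}}\label{S23}
We work in the barycentric coordinates of the subdivision, and write $u\le v$ for the coordinatewise order. Choose $\Lambda\ge2\lambda$ with $h\circ T\le\Lambda$ on $\Delta$, and put $\eta:=\lambda/(2\Lambda)\le1/4$.

For each zero $a\in\Delta$ of $\theta$, the set
\begin{equation*}
  U_a:=\{u\in\Delta\mid(1+\eta)u_i>a_i\text{ whenever }a_i>0\}
\end{equation*}
is an open neighborhood of $a$. If $u\in U_a$, then $a\le(1+\eta)u$, so $a$ lies in the smallest simplex containing $u$. Since $\theta$ is continuous, we can choose $\delta>0$ such that the $U_a$ cover the compact set $\Delta\cap\{\theta\le\delta\}$, which may be empty. By~(b) we may also assume that $W:=\Delta\cap\{\theta\ge\delta\}$ is nonempty and contractible.

Take a finite partition of unity $(\varphi_a)$ subordinate to this cover, and set $c(u):=\sum\varphi_a(u)a$ for $\theta(u)\le\delta$. Then $c$ is continuous with values in $\Delta$, and
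\begin{equation}\label{e24}
  0\le c(u)\le(1+\eta)u,\qquad\theta(c(u))=0.
\end{equation}
The last equality holds because $\theta$ is nonnegative and convex on simplices.

On the neighborhood $W':=\Delta\cap\{\theta\ge2\eta\delta\}$ of $W$, define
\begin{equation*}
  s=s(u):=\max\{0,1-\theta(u)/\delta\},\qquad\psi(u):=\frac{u-s\,c(u)}{1-s},
\end{equation*}
where $s\,c(u):=0$ if $s=0$. The map $\psi$ is continuous and is the identity on $W$. We have $\eta s\le\eta\le(1-s)/2$, so~\eqref{e24} gives
\begin{equation}\label{e25}
  \psi(u)\ge\frac{1-s-\eta s}{1-s}\,u\ge\frac u2.
\end{equation}
Hence $\psi(u)$ belongs to the smallest simplex containing $u$. If $s>0$, convexity applied to $u=(1-s)\psi(u)+s\,c(u)$ yields $\theta(\psi(u))\ge\theta(u)/(1-s)=\delta$. Thus $\psi$ retracts $W'$ onto $W$. In particular, $W$ is a compact contractible neighborhood retract of a finite polyhedron. By the Lefschetz theorem, every continuous self-map of $W$ has a fixed point.

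Let $v\in W$. By~(a) we have $Tv\ne0$, so we may set $\rho:=h(Tv)$ and $u:=Tv/\rho$. Then
\begin{equation}\label{e26}
  \theta(u)\ge\lambda\delta/\rho\ge2\eta\delta.
\end{equation}
Therefore $v\mapsto\psi(u)$ is a continuous self-map of $W$. Let $v$ be a fixed point, and put $s=s(u)$.

If $s=0$, then $Tv=\rho v$, and $\rho\ge\lambda$ by~(a), so the lemma holds. If $s>0$, then $1-s\ge\lambda/\rho$ by~\eqref{e26}. In the identity
\begin{equation*}
  Tv-\lambda v=\big(\rho(1-s)-\lambda\big)\,v+\rho s\,c(u),
\end{equation*}
the two coefficients are thus nonnegative, and their sum is $\rho-\lambda$. By~\eqref{e24} and~\eqref{e25}, we have $0\le c(u)\le2(1+\eta)v\le3v$. Hence $0\le Tv-\lambda v\le3(\rho-\lambda)v$.\qed

\section{Proof of Theorem B}\label{S3}
From now on $\Sigma$, $T$ and $\cB$ are those of Proposition~\ref{P13}.

\subsection{Ruling out cancellations}\label{S31}
Let $w_0,\dots,w_q$ be a Jordan chain with eigenvalue $\rho$. Let $\sigma$ be a cone of $\Sigma$ containing its cell, and put $v_n:=T^nw_0\in\sigma$.
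\begin{prop}\label{P31}
  There is an index $i$ such that the polynomials $P_m:=x_i\circ f^m$ have the following property. For each $m\ge0$, some rational linear form $L_m$ satisfies
  \begin{equation*}
    L_m(v)\le\deg_vP_m\ \text{ for $v\in\sigma$},\qquad
    L_m(v_n)=h(v_{n+m})\ \text{ for $n\ge0$}.
  \end{equation*}
\end{prop}
Taking $n=0$ gives $h_m(w_0)\ge h(v_m)$, and~\eqref{e15} gives the opposite inequality. In view of~\eqref{e21}, the proposition therefore implies Theorem~B~(i).
\begin{proof}
  Let $\Gamma$ be the group of sequences $(\rho^nQ(n))_{n\ge0}$, where $Q$ is a real polynomial. It is totally ordered by comparison for large $n$, and the shift $\tau$ is an order-preserving automorphism of $\Gamma$. By~\eqref{e21}, $(L(v_n))_n\in\Gamma$ for every linear form $L$. In particular, $\beta:=(h(v_n))_n$ is a positive element of $\Gamma$.

  For nonzero $P\in R$, write $\deg_vP=\max_LL(v)$ on $\sigma$ as in Proposition~\ref{P13}~(iii), and set
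  \begin{equation}\label{e31}
    \nu(P):=\max_L\,(L(v_n))_n\in\Gamma.
  \end{equation}
  This sequence agrees with $\deg_{v_n}P$ for large $n$, so $-\nu$ is a valuation, trivial on $k$. It suffices to find $i$ such that
  \begin{equation}\label{e32}
    \nu(x_i\circ f^m)=\tau^m\beta\quad\text{for all $m\ge0$},
  \end{equation}
  for we can then let $L_m$ be a form attaining the maximum in~\eqref{e31}.

  The graded ring $S:=\bigoplus_{\gamma\in\Gamma}\{\nu\le\gamma\}/\{\nu<\gamma\}$ of $R$ is a domain. Any $d+1$ polynomials satisfy a nontrivial relation over $k$, and its terms of largest $\nu$ give a nontrivial relation among their classes in $S$. Thus $S$ has transcendence degree at most $d$. From $f_*v_n\preceq v_{n+1}$ we get $\nu(P\circ f)\le\tau\nu(P)$. Hence $f^*$ induces a $k$-algebra endomorphism $\phi$ of $S$, which sends degree $\gamma$ to degree $\tau\gamma$.

  The domains $S_j:=\phi^j(S)$ form a decreasing sequence, so $S_j$ and $S_{j+1}$ have the same transcendence degree for some $j\le d$. A surjection between domains of the same finite transcendence degree over $k$ is injective. Consequently,
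  \begin{equation}\label{e33}
    \text{$\phi$ restricts to an injective endomorphism of $S_d$.}
  \end{equation}

  By~\eqref{e15}, $h_d(v_n)=h(v_{n+d})>0$ for all $n$. So there is an index $i$ with $\nu(x_i\circ f^d)=\tau^d\beta$. Since
  $\nu(x_i\circ f^d)\le\tau^d\nu(x_i)\le\tau^d\beta$, we have $\nu(x_i)=\beta$, and the class $a$ of $x_i$ in $S$ satisfies $\phi^d(a)\ne0$. By~\eqref{e33}, $\phi^m(a)\ne0$ for all $m$. This is~\eqref{e32}.
\end{proof}

\subsection{Passing to a limit}
For $N\ge0$, consider the functions
\begin{equation}\label{e34}
  \sum_{n=0}^N\lambda^{-n}h_n\qquad\text{and}\qquad\max_{0\le n\le N}\lambda^{-n}h_n.
\end{equation}
\begin{prop}\label{P32}
  Let $(H_j)$ be a sequence of functions of the form~\eqref{e34} such that $M_j:=H_j(v_\infty)\to\infty$. Then $T$ has a Jordan chain with eigenvalue $\lambda$ such that $\limsup_jH_j(w_0)/M_j>0$.
\end{prop}
\begin{proof}
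  By~\eqref{e11} and Proposition~\ref{P13}~(iii), the functions $H_j/M_j$ map $\Delta$ to $[0,1]$. They are convex and $A$-Lipschitz on each simplex. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly on $\Delta$, and hence pointwise on $\Sigma$. The limit $\theta$ is continuous, homogeneous, convex on each cone and nondecreasing for $\preceq$, and $\theta(v_\infty)=1$. It suffices to check the three hypotheses of Theorem~\ref{T23}.

  We have $h_n\circ f_*=h_{n+1}$ and $h_n\ge0$. For both types of functions in~\eqref{e34}, this gives
  \begin{equation*}
    H_j(Tv)\ge H_j(f_*v)\ge\lambda\big(H_j(v)-h(v)\big).
  \end{equation*}
  Dividing by $M_j\to\infty$ proves~(a).

  By Lemma~\ref{L11} and Proposition~\ref{P13}~(ii), the maps $r\circ\gamma_s$ contract $\Delta$ to $v_\infty$, and $v\preceq r(\gamma_s(v))$. They therefore preserve $\Delta\cap\{\theta\ge\delta\}$ for $0<\delta\le1$. This proves~(b).

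  Finally, suppose $v\in\Delta$ and $Tv=\rho v$ with $\rho>0$. Theorem~B~(i) and~\eqref{e11} give $\rho^n=h_n(v)\le\deg f^n$ for all $n$. Hence $\rho\le\lambda$, which is~(c).
\end{proof}

\subsection{Bounding the degrees}
We now prove Theorem~B~(ii). Since $\deg f^n\ge\lambda^n$, Proposition~\ref{P32} applies to the sums in~\eqref{e34}. Thus Jordan chains with eigenvalue $\lambda$ exist. Their vectors are linearly independent, so we can pick such a chain $w_0,\dots,w_\ell$ of maximal length. All $h(w_j)$ are positive, so part~(i) and~\eqref{e11} give
\begin{equation}\label{e35}
  h(w_0)\deg f^n\ge h_n(w_0)\asymp n^\ell\lambda^n.
\end{equation}

It remains to show that $\deg f^n=O(n^\ell\lambda^n)$. If this fails, there are integers $N_j\to\infty$ with $N_j^{-\ell}\lambda^{-N_j}\deg f^{N_j}\to\infty$. Put $H_j:=\max_{n\le N_j}\lambda^{-n}h_n$, so that $M_j/N_j^\ell\to\infty$. Proposition~\ref{P32} provides a chain $w'_0,\dots,w'_q$ with eigenvalue $\lambda$ and $\limsup_jH_j(w'_0)/M_j>0$. But $q\le\ell$, so part~(i) gives $H_j(w'_0)=O(N_j^\ell)=o(M_j)$. This contradiction finishes the proof of Theorem~B.\qed

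\section{Consequences of Theorem B}\label{S4}
We keep the chain $w_0,\dots,w_\ell$ just chosen. Let $C$ be a cell containing it, and let $B\in\cB$ agree with $T$ on $C$. Let $V\subset\R^I$ be the smallest subspace defined over $\Q$ that contains the chain. It lies in the span of one cone of $\Sigma$, so $\dim V\le d$. The subspace $V\cap B^{-1}V$ is also defined over $\Q$ and contains the chain, so $BV\subset V$.

\subsection{Proof of Theorem A}
Theorem~B and~\eqref{e35} show that $\deg f^n\asymp n^\ell\lambda^n$. The characteristic polynomial of $B|_V$ has rational coefficients and degree at most $d$. It vanishes at $\lambda$ to order at least $\ell+1$. Hence it is divisible by the $(\ell+1)$st power of the minimal polynomial of $\lambda$, and $(\ell+1)[\Q(\lambda):\Q]\le d$.\qed

\subsection{Proof of Corollary C}
We need to move the chain to a rational point. Let $v_n$ and $P_m$ be as in Proposition~\ref{P31}, and put $w:=w_0+\dots+w_\ell$.
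\begin{prop}\label{P41}
  There is an open cone $\Omega\subset V$ with $w\in\Omega\subset C$ such that every $v\in\Omega$ satisfies
  \begin{equation*}
    \deg_vP_m=h_m(v)=h(B^mv)\ \text{ for all $m\ge0$},
    \qquad h(B^mv)\asymp m^\ell\lambda^m.
  \end{equation*}
\end{prop}
A rational point of $\Omega$ is a divisorial valuation. Corollary~C thus follows from the proposition and the Cayley--Hamilton theorem for $B|_V$.
\begin{proof}
  We let $\Q$-linear maps $\mu:\R\to\R$ act on $\R^I$ coordinatewise. They commute with all rational linear maps.

  The eigenvector $u:=w_\ell/h(w_\ell)$ satisfies $h_m(u)=\lambda^m$ by Theorem~B~(i). The points $u\pm\e\mu(u)$ lie in the smallest cone of $\Sigma$ containing $u$, for some $\e>0$ depending only on $\mu$. On this cone, $h_m$ dominates a rational linear form that takes the value $\lambda^m$ at $u$. Hence
  \begin{equation*}
    \lambda^m\pm\e\mu(\lambda^m)\le h_m(u\pm\e\mu(u))=O(\deg f^m).
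  \end{equation*}
  Let $\mu$ extend the real or the imaginary part of an embedding $\Q(\lambda)\to\C$. We find that no conjugate of $\lambda$ has modulus greater than $\lambda$. Now, for any $\mu$ and any $c\in\R$, the sequence $\mu(c\lambda^n)$ is a linear combination of the $n$th powers of these conjugates. Therefore $\mu(c\lambda^n)=O(\lambda^n)$.

  The cell $C$ is defined by finitely many rational inequalities $L\ge0$, among which we include all $t_i\ge0$. For such an $L$,
  \begin{equation*}
    L(B^n\mu(w_j))=\sum_{s\ge0}\binom ns\mu\big(\lambda^nL(w_{j+s})\big)
    =O\Big(\lambda^n\sum_{s\ge0}\binom nsL(w_{j+s})\Big)=O\big(L(B^nw)\big),
  \end{equation*}
  because the terms with $L(w_{j+s})=0$ vanish. The vectors $\mu(w_j)$ span $V$. So all $v\in V$ close enough to $w$ satisfy
  \begin{equation*}
    |L(B^n(v-w))|\le\tfrac12L(B^nw)\quad\text{for all $n$ and all such $L$}.
  \end{equation*}
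  Let $\Omega$ be the open cone generated by a small neighborhood of $w$ in $V$. For $v\in\Omega$, the whole orbit $(B^nv)$ stays in $C$. Thus $T^nv=B^nv$, and $h(B^nv)\asymp h(B^nw)\asymp n^\ell\lambda^n$.

  The rational forms $L_m$ and $h\circ B^m$ agree at all $v_n$, hence on the chain, hence on $V$. Together with~\eqref{e15}, this gives
  \begin{equation*}
    h(B^mv)=L_m(v)\le\deg_vP_m\le h_m(v)\le h(B^mv)
  \end{equation*}
  for $v\in\Omega$.
\end{proof}

\subsection{Proof of Corollary D}
We begin with the upper bound. Fix a place of a number field over which $f$ is defined, and work over the corresponding complete algebraically closed field, with the maximum norm. Let $s_n$ be the supremum of $\log^+\|f^n\|$ on the closed unit polydisc. The maximum principle gives
\begin{equation*}
  \log^+\|f^n(y)\|\le s_n+\deg(f^n)\log^+\|y\|.
\end{equation*}
Applying this at the point $f(y)$ shows that $s_{n+1}\le s_n+s_1\deg f^n$. Moreover, $s_0=0$, and $s_1=0$ at almost all places. Summing over all places, we obtain
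\begin{equation*}
  \hgt(f^n(y))\le\deg(f^n)\hgt(y)+O\Big(\sum_{j<n}\deg f^j\Big).
\end{equation*}
Since $\lambda>1$, Theorem~A bounds the right-hand side by a constant times $n^\ell\lambda^n(1+\hgt(y))$.

\medskip
For the lower bound we construct orbits that escape $p$-adically, as in~\cite{KS14}. Following Amerik~\cite{Ame11}, we start from a periodic point modulo $p$. In characteristic zero we have $\Sigma=\Sigma(X,Z)$ with $\A^d\subset X$. Let $J$ be the set of indices at which $w$ has a nonzero coordinate, so that $V\subset\R^J$. Choose $v\in\Omega$ such that the $v(z_j)$, $j\in J$, are positive integers.

\smallskip
\emph{Step 1: initial forms.}
Expand $P_m=\sum c_\alpha z^\alpha$ as in~\S\ref{S12}. Let $a_m\in\kappa_J[z^{\pm1}]$ be the sum of the terms with $-v(z^\alpha)=\deg_vP_m$. If $c_\alpha\ne0$, the rational linear form $u\mapsto-u(z^\alpha)$ is at most $h\circ B^m$ on the open set $\Omega$. So these two forms agree at $v$ if and only if they agree on $V$, that is, at all $v_n$. Hence $a_m$ is also the initial form of $P_m$ for the function $\nu$ of~\S\ref{S31}.

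Taking initial forms embeds the graded ring $S$ in $\kappa_J[z^{\pm1}]$. By~\eqref{e32}, we have $a_{m+1}=\phi(a_m)$. The field generated by the $a_m$ with $m\ge d$ is a subfield of $\kappa_J(z)$, so it is finitely generated over $k$. Say it is generated by $a_d,\dots,a_{d+s-1}$, and put $\mathbf a_m:=(a_m,\dots,a_{m+s-1})$. There are then polynomials $Q,Q'$ with $Q(\mathbf a_d)\ne0$ such that
\begin{equation}\label{e41}
  a_{m+s}\,Q(\mathbf a_m)=Q'(\mathbf a_m)
\end{equation}
holds for $m=d$. Applying $\phi$ shows that it holds for all $m\ge d$. By~\eqref{e33}, the formula
\begin{equation*}
  g(y_1,\dots,y_s):=(y_2,\dots,y_s,Q'(y)/Q(y))
\end{equation*}
defines a dominant rational self-map of the variety $Y:=\Spec k[\mathbf a_d]\subset\A^s$.

\smallskip
\emph{Step 2: spreading out.}
Choose an affine open set $U\subset X$ that meets $E_J$, that avoids $E_i$ for $i\notin J$, and on which the $z_j$ are equations of the $E_j$ and define a smooth morphism $z:U\to\A^J$. Choose a ring $\cO$, obtained from the integers of a number field by inverting one element, that contains the coefficients of $f$, $Q$ and $Q'$. After enlarging $\cO$, we can find a model $\Spec\cA$ of $U$ such that $z:\Spec\cA\to\A^J_\cO$ is smooth and $x_1,\dots,x_d\in\cA[z^{-1}]$.

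Put $\cA_0:=\cA/(z)$. It is flat over $\cO$, so it embeds in $\kappa_J$. Filter $\cA$ by the ideals $(z^\alpha\mid v(z^\alpha)\ge n)$. By flatness over $\cO[z]$, the graded ring is $\cA_0[z]\subset\kappa_J[z]$, so this filtration computes $v$ on $\cA$. After clearing denominators, we see that $a_m\in\cA_0[z^{\pm1}]$, and that $P_m$ is a finite sum
\begin{equation}\label{e42}
  P_m=\sum\tilde c_\alpha z^\alpha,\qquad\tilde c_\alpha\in\cA,\quad-v(z^\alpha)\le\deg_vP_m.
\end{equation}
Reducing modulo $(z)$ the coefficients of the terms where equality holds gives $a_m$.

\smallskip
\emph{Step 3: reduction modulo $p$.}
Fix a large prime $p$ and an embedding $\overline\Q\subset\overline\Q_p$, and reduce to $\overline\F_p$. The reduction $Y_p$ is irreducible, and both $g$ and the morphism $\mathbf a_d:\Spec\cA_0[z^{\pm1}]\to Y$ stay dominant. Let $Y^\circ\subset Y_p$ be a nonempty open subset of the image of $\mathbf a_d$ on which $y_1Q$ does not vanish.

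We use the following theorem of Hrushovski (see~\cite{Var18}): if $g$ is a dominant rational self-map of a geometrically irreducible variety over a finite field, then some $\overline\F_p$-point is sent by $g$ to its image under a power of the Frobenius of that field. Applied to $Y^\circ$, it gives a point whose whole $g$-orbit lies in $Y^\circ$. Let $(\bar y,\bar\zeta)$ be a preimage of this point under $\mathbf a_d$, where $\bar y\in(\Spec\cA_0)(\overline\F_p)$ and $\bar\zeta\in(\overline\F_p^{\,*})^J$. By~\eqref{e41} and induction, the points $\mathbf a_m(\bar y,\bar\zeta)$, $m\ge d$, run through this orbit. In particular, $a_m(\bar y,\bar\zeta)\ne0$ for all $m\ge d$.

Consider the points $y\in(\Spec\cA)(\overline\Z_p)$ such that $y$ reduces to $\bar y$ and each $p^{-v(z_j)}z_j(y)$ is a unit reducing to $\bar\zeta_j$. They form a $p$-adically open subset of $\A^d(\overline\Q_p)$. It is nonempty by Hensel's lemma, since $z$ is smooth. For such a point and $m\ge d$, formula~\eqref{e42} shows that $p^{\deg_vP_m}P_m(y)$ reduces to $a_m(\bar y,\bar\zeta)\ne0$. Hence
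\begin{equation*}
  \log\|f^m(y)\|_p\ge\log|P_m(y)|_p=(\deg_vP_m)\log p.
\end{equation*}
By Proposition~\ref{P41}, the last term is comparable to $m^\ell\lambda^m$. If $y$ is algebraic, its orbit is defined over a fixed number field, so $\hgt(f^m(y))$ is at least a positive constant times $\log\|f^m(y)\|_p$. The algebraic points of a nonempty $p$-adically open set are Zariski dense, and the corollary follows.\qed

\end{document}
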